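\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{prop}{Proposition}[section]
\newtheorem{theo}[prop]{Theorem}
\newtheorem{coro}[prop]{Corollary}
\newtheorem{lemm}[prop]{Lemma}
\numberwithin{equation}{section}

\newcommand{\C}{{\mathbb C}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\bH}{{\mathbb H}}
\newcommand{\cB}{{\mathcal B}}
\newcommand{\cC}{{\mathcal C}}
\newcommand{\cD}{{\mathcal D}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cN}{{\mathcal N}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cP}{{\mathcal P}}
\newcommand{\cQ}{{\mathcal Q}}
\newcommand{\cT}{{\mathcal T}}
\newcommand{\cU}{{\mathcal U}}
\newcommand{\cX}{{\mathcal X}}
\newcommand{\cY}{{\mathcal Y}}
\newcommand{\fj}{{\mathfrak j}}
\newcommand{\ft}{{\mathfrak t}}
\newcommand{\Tb}{{\mathcal T}^{\mathrm{bir}}}
\newcommand{\GL}{\mathrm{GL}}
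\newcommand{\Cr}{\mathrm{Cr}}
\newcommand{\St}{\mathrm{St}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Cl}{\operatorname{Cl}}
\newcommand{\Cone}{\operatorname{Cone}}
\newcommand{\Ind}{\operatorname{Ind}}
\newcommand{\ch}{\operatorname{ch}}

\begin{document}
\title[Cusp forms and Cremona groups]{Cusp forms in the cohomology of Cremona groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Every regular algebraic cusp form for $\GL_n$ over $\Q$ occurs in the cohomology of the centralizer of an element of finite order in the Cremona group of rank $n$. Forms of conductor one occur in the cohomology of the Cremona group itself. For the centralizer of the $N$-torsion of the torus, with $N$ large, we prove analogues of the Solomon--Tits and Noether--Castelnuovo theorems.
\end{abstract}

\maketitle

\section{Introduction}
\label{sec.intro}

Fix $n\ge 2$ and a finite subgroup $G$, possibly trivial, of the torus $T=(\C^\times)^n$. The automorphisms of $T$ that fix $G$ pointwise form a congruence subgroup
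$$
\Gamma=\Gamma(G,n)\subset \GL_n(\Z).
$$
Kontsevich, Pestun, and Tschinkel \cite{KPT} attached to each $n$-dimensional $G$-variety a birational invariant, with values in a group of symbols $\cB_n(G)$. Their work, together with the comparison theorem of Kresch and Tschinkel \cite{KT}, expresses $\cB_n(G)\otimes\Q$ through the homology of $\Gamma$. For the antisymmetric quotient, defined when $G\neq 1$, the formula is
\begin{equation}
\label{eqn:symbols}
\cB_n^-(G)\otimes\Q\simeq \bigoplus H_0(\Gamma,\St_n\otimes\det)\otimes\Q .
\end{equation}
Here $\St_n=\widetilde H_{n-2}(\cT,\Z)$ is the Steinberg module, $\cT$ is the Tits building of $\Q^n$, and the sum is over the $\GL_n(\Z)$-orbits of embeddings $G\to T$.

Thus cusp forms appear in the relations among symbols, a link which \cite{KT} singles out as intriguing. We show that they are present in birational geometry itself, and that this holds for cohomological cusp forms of every rank, weight, and level.

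Let $\Cr_n(G)$ be the centralizer of $G$ in the Cremona group $\Cr_n(\C)$. It contains the monomial group
$$
\cN=T\rtimes\Gamma .
$$
We regard these as discrete groups. Since $t\mapsto t^2$ acts on $H^d(T,\Q)$ by $2^d$, the Hochschild--Serre spectral sequence gives a canonical splitting
\begin{equation}
\label{eqn:split}
H^i(\cN,\Q)=\bigoplus_{q+d=i}H^q(\Gamma,H^d(T,\Q)).
\end{equation}
The \emph{interior cohomology} of a $\Gamma$-module $V$ is
$$
H^q_!(\Gamma,V)=\ker\big(H^q(\Gamma,V)\to H^q_\Gamma(\cT,V)\big).
$$
It consists of the classes that vanish on the Borel--Serre boundary \cite{BS}.

\begin{theo}
\label{theo:main}
Let $V$ be an irreducible algebraic representation of $\GL_n$ over $\Q$. There exist an integer $d$ and a $\GL_n(\Z)$-equivariant surjection $H^d(T,\Q)\to V$ such that, for every $q$, the image of
$$
H^{q+d}(\Cr_n(G),\Q)\to H^q(\Gamma,H^d(T,\Q))\to H^q(\Gamma,V)
$$
contains $H^q_!(\Gamma,V)$.
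\end{theo}

Interior cohomology contains cuspidal cohomology \cite{Borel}. We say that a cusp form \emph{occurs} in the cohomology of $\Cr_n(G)$ if it contributes to some $H^*(\Gamma,V)\otimes\C$ and its contribution lies in the complexified image of a map as above. The theorem specializes as follows.
\begin{itemize}
\item {\bf Cyclic groups:} Let $G=\mu_N$ act on one coordinate. A regular algebraic cuspidal automorphic representation of $\GL_n$ over $\Q$ of conductor $N$ contributes to the cohomology of $\Gamma$, for a suitable $V$ \cite{Clozel,JPSS}. So it occurs in the cohomology of $\Cr_n(\mu_N)$.
\item {\bf The Cremona group:} For $G=1$, all such representations of conductor one occur in the cohomology of $\Cr_n(\C)$. They exist for every $n$; an example is the $(n-1)$st symmetric power of Ramanujan's $\Delta$ \cite{NT}.
\item {\bf Symbols:} The dual of a summand of \eqref{eqn:symbols} maps onto $H^{n-1}_!(\Gamma,\det)$. The cusp forms seen by $\cB_n^-(G)$ correspond to the case $V=\det$, $q=n-1$.
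\end{itemize}

\subsection*{Large level}
Now let $G=T[N]\simeq(\Z/N\Z)^n$, so that $\Gamma$ is the principal congruence subgroup. For large $N$ we determine the structure of $\Cr_n(G)$.

For a rationally connected $G$-variety $X$, let $\Tb(X)$ be the poset of equivariant dominant rational maps $X\dashrightarrow Z$ with rationally connected general fiber and $0<\dim Z<\dim X$. We identify such a map with the subfield $\C(Z)$, and a poset with its order complex. The quotient tori of $T$ give an inclusion
$$
\cT\subset\Tb:=\Tb(T).
$$

\begin{theo}
\label{theo:tits}
There is a constant $N_0(n)$ such that the following holds for $G=T[N]$, $N\ge N_0(n)$. Attaching to $\Tb$ a cone over $g\cT$, for each $g\in\Cr_n(G)/\cN$, produces a contractible complex. Hence the reduced homology of $\Tb$ is concentrated in degree $n-2$, and
$$
\widetilde H_{n-2}(\Tb,\Z)\simeq\Ind_{\cN}^{\Cr_n(G)}\St_n .
$$
\end{theo}

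At large level this gives an exact form of Theorem~\ref{theo:main}, and a description of the symbol group that mentions neither symbols nor lattices.

\begin{coro}
\label{coro:exact}
Let $G=T[N]$, $N\ge N_0(n)$.\\
$\mathrm{(i)}$ With any coefficients, restriction is an isomorphism
$$
H^*_{\Cr_n(G)}(\Cone\Tb,\Tb)\simeq H^*_{\cN}(\Cone\cT,\cT).
$$
In particular, every class in $H^q_!(\Gamma,\Z)$ extends to $H^q(\Cr_n(G),\Z)$.\\
$\mathrm{(ii)}$ We have
$$
\cB_n^-(G)\otimes\Q\simeq\bigoplus_X H_0\big(\mathrm{Bir}^G(X),\widetilde H_{n-2}(\Tb(X),\Q)\big),
$$
where $X$ runs over the equivariant birational types of rationally connected $n$-folds with faithful $G$-action.
\end{coro}

An \emph{elementary transformation} is a map of the form
$$
(y_1,\dots,y_n)\mapsto\big(y_1,\dots,y_{n-1},\,y_n\,h(y_1^N,\dots,y_{n-1}^N)\big),
$$
where $y_1,\dots,y_n$ is a basis of the character lattice of $T$ and $h$ is a nonzero rational function.

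\begin{theo}
\label{theo:noether}
Let $G=T[N]$, $N\ge N_0(n)$. Then $\Cr_n(G)$ is generated by $\Gamma$ and the elementary transformations. For $n\ge3$ the elementary transformations suffice. For $n=2$ they generate a normal subgroup, and the quotient is the fundamental group of the compact modular curve $X(N)$.
\end{theo}

By contrast, $\Cr_n(\C)$ is not generated by linear and de Jonqui\`eres maps when $n\ge3$ \cite{BLZ}.

Cohomology classes of degree one on Cremona groups were constructed in \cite{BLZ,LS}, and on their equivariant versions in \cite{KTmaps}. Stable homology is studied in \cite{Szymik}. Closest to our approach is the work of He \cite{He}, who derived from the Sarkisov program a contractible complex and a spectral sequence for the homology of birational automorphism groups. Section~\ref{sect:fano} uses the same circle of ideas, which goes back to \cite{SC,HM,Kal}.

The main step is to separate the toric Fano varieties from all the others, cohomologically. In Section~\ref{sect:char} we construct a characteristic class which is nilpotent on algebraic groups of rank less than $n$, and whose inversion makes a group of rank $n$ indistinguishable from the normalizer of its torus. This is modeled on localization in equivariant cohomology \cite{Quillen}. Theorem~\ref{theo:main} is deduced in Section~\ref{sect:ext}, and large level is treated in Section~\ref{sect:level}. The integers $d$ and $N_0(n)$ depend on the boundedness of Fano varieties, and we do not estimate them.

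\section{Fano models and fibrations}
\label{sect:fano}

In this section $k$ is a field containing $\C$, and $K$ is the function field of a geometrically rationally connected $k$-variety of dimension $n\ge1$, with a faithful action of a finite abelian group $G$. Let $\cC$ be the centralizer of $G$ in $\Aut(K/k)$. Models, divisors, subfields, and automorphism groups of models are taken over $\bar k$. The word \emph{invariant} refers to $G\times\mathrm{Gal}(\bar k/k)$. Nonclosed fields are needed only in Section~\ref{sect:level}.

We use the following results of \cite{BCHM} on projective klt pairs $(W,\Delta)$ with $\Delta$ big. If $K_W+\Delta$ is pseudo-effective over a base, there is a log terminal model over that base, on which the adjoint divisor is relatively semiample. As $\Delta$ varies in a finite-dimensional rational family, the pseudo-effective locus is locally a rational polyhedron. If $K_W+\Delta\sim_\Q0$ and $W$ is $\Q$-factorial, then $W$ is a Mori dream space. We also use that varieties with canonical singularities and nef and big anticanonical class are rationally connected \cite{Zhang}, and form a bounded family in each dimension \cite{Birkar}.

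For a $\Q$-effective divisor $D$ on a normal projective model, let $L(D)$ be the field generated by ratios of sections of multiples of $D$. This is the function field of the base of the Iitaka fibration. We need three kinds of objects.
\begin{itemize}
\item A \emph{fibration} is a subfield $L$ defining a map with rationally connected general fiber, whose base has dimension between $1$ and $n-1$.
\item A \emph{Fano model} is a projective model $X$ with canonical singularities and $-K_X$ ample. Let $\cD(X)$ be the set of divisorial valuations of discrepancy zero over $X$, including the divisors on $X$. These are the prime divisors of a $\Q$-factorial terminalization $Y\to X$. They determine the anticanonical ring, and hence $X$. A fibration \emph{belongs to} $X$ if it equals $L(D)$ for a divisor $D$ on $Y$.
\item A \emph{polarization} is the class of a big and base point free divisor on a smooth projective model, identified with its pullbacks.
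\end{itemize}

Let $\cX$ be the simplicial complex whose vertices are the invariant Fano models and the invariant fibrations, and whose simplices are the nonempty sets
\begin{equation}
\label{eqn:simplex}
\sigma=\{X_1,\dots,X_r,L_1,\dots,L_s\},\qquad r,s\ge0,
\end{equation}
such that
$$
\cD(X_1)\supsetneq\dots\supsetneq\cD(X_r),\qquad L_1\subsetneq\dots\subsetneq L_s,
$$
and each $L_j$ belongs to each $X_i$. Let $\cE$ be the full simplex on the set of invariant polarizations. It is contractible.

\begin{prop}
\label{prop:map}
The complex $\cX$ is finite-dimensional, and there is a $\cC$-equivariant continuous map $\Phi:\cE\to\cX$.
\end{prop}

The proof rests on two lemmas.

\begin{lemm}
\label{lemm:aut}
Let $\sigma$ be as in \eqref{eqn:simplex}, with $r\ge1$. Then $\Aut^0(X_1)$ fixes all vertices of $\sigma$ and all elements of $\cD(X_1)\setminus\cD(X_r)$. Moreover, $r$ is bounded in terms of $n$.
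\end{lemm}

\begin{proof}
Let $Y$ be a terminalization of $X_1$. The connected linear group $\Aut^0(X_1)$ permutes $\cD(X_1)$, so it acts on the finitely generated group $\Cl(Y)$. It has no nontrivial finite quotients, so this action is trivial. Thus it fixes every $L(D)$.

A rational function with no poles along $\cD(X_r)$ is constant. Hence each divisor in $\cD(X_1)\setminus\cD(X_r)$ is the only member of its linear system on $Y$, and is therefore fixed. It follows that each $\cD(X_i)$ is preserved. For the same reason, these divisors are linearly independent in $\Cl(Y)$. The rank of $\Cl(Y)$ is bounded, since $Y$ lies in a bounded family.
\end{proof}

\begin{lemm}
\label{lemm:adjoint}
Let $A$ be a big semiample $\Q$-divisor on a smooth projective variety $W$. Suppose that $D\sim_\Q K_W+A$ is effective and not big.\\
$\mathrm{(i)}$ If $\kappa(D)=0$, there is a Fano model $X$ such that $\cD(X)$ is the set of prime divisors of $W$ outside the support of $D$.\\
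$\mathrm{(ii)}$ If $\kappa(D)>0$, then $L(D)$ is a fibration.
\end{lemm}

\begin{proof}
For (i), let $\Delta\sim_\Q A$ be a small multiple of a general member of a free linear system. Then $(W,\Delta)$ is terminal. On a log terminal model $Y$ we have $K_Y+\Delta_Y\sim_\Q0$, so $W\dashrightarrow Y$ contracts exactly the components of $D$. None of these is a component of $\Delta$, hence $(Y,\Delta_Y)$ is terminal. The class $-K_Y\sim_\Q\Delta_Y$ is big and movable. After a small $\Q$-factorial modification, which is crepant for the pair, it is semiample. We take for $X$ its ample model.

For (ii), we may assume that the Iitaka fibration is a morphism. A very general fiber $F$ satisfies $\kappa(K_F+A|_F)=0$. By (i) it has a Fano model, so it is rationally connected.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:map}]
The dimension is finite by Lemma~\ref{lemm:aut}. Let $A_1,\dots,A_m$ be vertices of $\cE$, defined on a common model $W$. Put
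$$
D_t=K_W+\sum t_iA_i,\qquad P=\{t\in\R^m_{\ge0}: D_t\text{ is pseudo-effective}\}.
$$
The set $P$ does not depend on $W$. It omits $0$ because $W$ is uniruled, and its complement in the orthant is bounded because the $A_i$ are big. So $P$ is a rational polyhedron, and $D_t$ is $\Q$-effective for rational $t\in P$.

The points of $P$ where $D_t$ is not big form a union of bounded faces, which meets each ray of the orthant exactly once. By radial projection, these faces subdivide the simplex spanned by the $A_i$. The subdivisions are compatible with setting some $t_i=0$. We obtain a $\cC$-invariant decomposition of $\cE$ into cells.

For a cell $c$, choose a rational point $t$ in the relative interior of the corresponding face, and an effective $D_c\sim_\Q D_t$. If $c'\subset c$, then by convexity
\begin{equation}
\label{eqn:convex}
D_c\sim_\Q\epsilon D_{c'}+(\text{effective}),\qquad\text{for some }\epsilon>0.
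\end{equation}
Let $v(c)$ be the Fano model or fibration attached to $D_c$ by Lemma~\ref{lemm:adjoint}. It is independent of $t$, by \eqref{eqn:convex} with $c'=c$. It is independent of $W$, since passing to a higher model adds every exceptional divisor to the support of $D_c$. Therefore $v(c)$ is invariant, and $v$ is $\cC$-equivariant.

It remains to check that $v$ sends chains of cells to simplices. Let $c'\subset c$. By \eqref{eqn:convex}, we have $L(D_{c'})\subset L(D_c)$. If $\kappa(D_c)=0$, the support of $D_c$ contains that of $D_{c'}$, so $\cD(v(c'))\supset\cD(v(c))$.

Suppose finally that $\kappa(D_{c'})=0<\kappa(D_c)$. We may assume that there is a morphism $\pi:W\to Y$ to a terminalization of $v(c')$. The components of $D_{c'}$ are then exactly the $\pi$-exceptional divisors. For small $\epsilon>0$, the divisor
$$
D_{c'}+\epsilon D_c-\epsilon\,\pi^*\pi_*D_c
$$
is effective and exceptional. Hence
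$$
L(D_c)=L(D_{c'}+\epsilon D_c)=L(\pi_*D_c),
$$
and $v(c)$ belongs to $v(c')$. So $v$ defines a simplicial map $\Phi$ on the barycentric subdivision.
\end{proof}

\subsection*{Tori}
A \emph{coordinate system} consists of $G$-semi-invariants $y_1,\dots,y_n$ with $K=k(y_1,\dots,y_n)$. Rescaling the $y_i$ defines a \emph{coordinate torus} $S\subset\cC$, which contains $G$.

By Reichstein and Youssin \cite[Theorem~1.1 and Section~2]{RY}, the exterior product of the weights of the $y_i$ in $\bigwedge^nG^\vee$ is independent of the coordinate system, up to sign. Moreover, two generating $n$-tuples in $G^\vee$ have the same product up to sign if and only if they differ by an element of $\GL_n(\Z)$. Consequently, all coordinate tori are conjugate in $\cC$. For $K=k(T)$, the normalizer of $T$ in $\cC$ is $\cN$.

The fibrations fixed by $S$ are the function fields of quotient tori. Indeed, the tangent distribution of such a fibration is $S$-invariant, so its leaves are cosets of a subtorus. These fibrations form a copy $\cT_S$ of the Tits building.

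\section{Characteristic classes}
\label{sect:char}

Unless stated otherwise, varieties and algebraic groups in this section are defined over $\bar\Q$. Let $\Lambda$ be the exterior algebra on odd generators $\theta_1,\dots,\theta_n$. For an affine variety $Z$, let $Z^\sharp$ be the affine superscheme with
$$
Z^\sharp(R)=Z\big((\Lambda\otimes R)_{\mathrm{even}}\big)
$$
for supercommutative algebras $R$. Its functions are the iterated differential forms of \cite{KS}. For a linear algebraic group $J$, let $\bH^*(J)$ be the cohomology of the supergroup $J^\sharp$, computed by the standard complex $\cO((J^\sharp)^\bullet)$.

Let $\Omega=\Omega^*_{\C/\Q}$. Partition a transcendence basis of $\C$ into $n$ infinite blocks. The de Rham differential splits accordingly as a sum of odd derivations $\partial_1+\dots+\partial_n$. The map
\begin{equation}
\label{eqn:taylor}
\C\to(\Lambda\otimes\Omega)_{\mathrm{even}},\qquad z\mapsto(1+\theta_1\partial_1)\cdots(1+\theta_n\partial_n)z,
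\end{equation}
is a homomorphism of $\bar\Q$-algebras. It gives natural maps $Z(\C)\to Z^\sharp(\Omega)$, and hence a natural ring homomorphism to the cohomology of the discrete group,
$$
\ch:\bH^*(J)\to H^*(J(\C),\Omega).
$$

Let $\fj$ be the Lie algebra of $J$. We have $J^\sharp=J\ltimes U$, where $\cO(U)$ is the graded dual of the enveloping algebra of the Lie superalgebra $\fj\otimes\Lambda^{>0}$. So the cohomology of $U$ is that of the Chevalley--Eilenberg algebra $C(\fj)$ of $\fj\otimes\Lambda^{>0}$. The Hochschild--Serre spectral sequence reads
\begin{equation}
\label{eqn:HS}
H^a\big(J,H^b(C(\fj))\big)\Rightarrow\bH^{a+b}(J).
\end{equation}
It involves the cohomology of the algebraic group $J$, which vanishes for $a>\dim J$.

We give $C(\fj)$ a second grading, placing the dual of $\fj\otimes\Lambda^i$ in degree $1-i$. It becomes a commutative dg algebra in degrees $\le0$, with $\cO(\fj^n)$ in degree zero. Its cohomology in degree zero is the coordinate ring of the scheme of commuting $n$-tuples in $\fj$. Thus $C(\fj)$ is a derived commuting scheme; see \cite{BFPRW} for the case of pairs.

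The coefficient of $\theta_a$ defines an odd $1$-cocycle on $J^\sharp$ with values in $\fj$. By cup product, a $J$-invariant polynomial of degree $b$ on $\fj^n$ gives a class in $\bH^b(J)$, naturally in $J$.

For the torus we have
$$
\bH^*(T)=C(\ft)\supset\cO(\ft^n).
$$
If $x$ is a character of $T$, then $\ch$ sends the linear form $x(\xi_a)$ on $\ft^n$ to the homomorphism $t\mapsto\partial_a\log x(t)$, up to sign. Using the cocharacter lattice to normalize determinants, put
$$
\delta=\det(\xi_1,\dots,\xi_n)^2\in\cO(\ft^n)^{\GL_n(\Z)}.
$$

Now suppose that $J$ contains $T$ as its own centralizer, and let $J_T$ be the normalizer of $T$ in $J$. Choose an embedding $J\subset\GL_r$. The trace form is positive definite on the cocharacter lattice. Hence there is a rational multiple $f$ of the invariant polynomial
$$
\det\big(\mathrm{tr}(\xi_a\xi_b)\big)_{1\le a,b\le n}
$$
that restricts to $\delta$ on $\ft^n$. We call $f\in\bH^{2n}(J)$ a \emph{Gram class}.

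\begin{prop}
\label{prop:loc}
$\mathrm{(i)}$ Restriction induces an isomorphism
$$
\bH^*(J)[1/f]\simeq\bH^*(J_T)[1/\delta].
$$
$\mathrm{(ii)}$ There is an integer $e$, depending only on $n$ and $r$, such that $\ch(f)^e$ vanishes on every complex algebraic subgroup of $J(\C)$ of rank less than $n$.
\end{prop}

We need a standard criterion, cf.\ \cite[Section~2]{CK}.

\begin{lemm}
\label{lemm:whitehead}
Let $C\to C'$ be a map of commutative dg algebras in degrees $\le0$. Assume that each is a symmetric algebra on a finitely generated projective module over its degree zero part, and that this part is smooth. Assume also that the map is bijective on closed points of $\operatorname{Spec}H^0$, and induces quasi-isomorphisms of tangent complexes at these points. Then it is a quasi-isomorphism.
\end{lemm}

\begin{proof}
Filter both algebras by the powers of the maximal dg ideal of a closed point. The associated graded algebras are the symmetric algebras on the cotangent complexes. So the map of completions is a quasi-isomorphism. The graded components are finitely generated modules, so completion commutes with cohomology. The map on $\operatorname{Spec}H^0$ is therefore \'etale and bijective, hence an isomorphism. Each $H^i(C)\to H^i(C')$ is then a map of finitely generated modules which is an isomorphism on all completions.
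\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:loc}]
The value of $f$ on a commuting tuple depends only on the semisimple parts of its entries. These lie in the Lie algebra of a torus, and $f$ vanishes unless they are linearly independent.

For (i), the quotient $J/J_T$ is affine, because $J_T$ is reductive. By \eqref{eqn:HS} and Shapiro's lemma, it suffices to show that
$$
C(\fj)[1/f]\to\Ind_{J_T}^J\big(C(\ft)[1/\delta]\big)
$$
is a quasi-isomorphism, where $\Ind$ is algebraic induction. We apply Lemma~\ref{lemm:whitehead}.

Let $\xi$ be a commuting tuple with $f(\xi)\ne0$. After conjugation, its semisimple parts form a basis of $\ft$. The nilpotent parts centralize $\ft$, so they vanish. Two bases of $\ft$ can be conjugate only by an element of $J_T$. This gives the bijection on closed points.

At a basis $\xi$ of $\ft$, the tangent complex of $C(\fj)$ is
$$
\fj\otimes\Lambda^1\to\fj\otimes\Lambda^2\to\dots\to\fj\otimes\Lambda^n,
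$$
with differential $[\sum\xi_a\theta_a,\,\cdot\,]$. Write $\fj=\ft\oplus\bigoplus_{\alpha\neq0}\fj_\alpha$. The differential vanishes on the $\ft$-part. The $\fj_\alpha$-part is the Koszul complex of the nonzero vector $\sum\alpha(\xi_a)\theta_a$, with its initial term removed. Its only cohomology is a copy of $\fj_\alpha$, tangent to the orbit of $\xi$. The total cohomology is thus $\fj/\ft\oplus(\ft\otimes\Lambda^{>0})$, which is the tangent complex of the induced algebra.

For (ii), let $J'$ be such a subgroup. By transfer, we may assume that it is connected. The class $\ch(f)$ comes from $\GL_r(\C)$, so we may conjugate $J'$ in that group. We arrange that $J'$ is block upper triangular, with irreducible diagonal blocks. Its image $J''$ in the block diagonal group is reductive of rank less than $n$. Reductive groups and their representations are defined over $\bar\Q$, so after a further conjugation the subgroup $J''$ is defined over $\bar\Q$.

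On block triangular matrices, $f$ depends only on the diagonal blocks. So the restriction of $\ch(f)$ to $J'$ is pulled back from $J''(\C)$. Now $f$ vanishes on all commuting $n$-tuples in $\fj''$. By the Nullstellensatz, some $f^e$ lies in the ideal of the commuting scheme. The exponent $e$ is bounded in terms of the degrees of the polynomials and the number of variables, hence in terms of $n$ and $r$. Since $J''$ is reductive, \eqref{eqn:HS} shows that $f^e=0$ in $\bH^*(J'')$.
\end{proof}

\section{Extension of interior classes}
\label{sect:ext}

We return to $K=\C(T)$ and $\cC=\Cr_n(G)$. Call a vertex of $\cX$ \emph{toric} if it is a Fano model $X$ whose stabilizer $\cC_X\subset\Aut(X)$ has rank $n$. A maximal torus of $\cC_X$ then has a dense orbit and is its own centralizer. So it contains $G$, is a coordinate torus, and is conjugate to $T$.

Let $\cP$ be the poset of simplices of $\cX$. Consider the following upward closed subposets:
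\begin{itemize}
\item $\cU$, the simplices with a toric vertex;
\item $\cU'$, the simplices with a vertex that is not toric;
\item $\cU_{\rm nt}\subset\cU$, those which contain a nontoric Fano model;
\item $\cU_{\rm fib}\subset\cU$, those which contain a fibration.
\end{itemize}
On the level of order complexes we have
\begin{equation}
\label{eqn:cover}
\cP=\cU\cup\cU',\qquad \cU\cap\cU'=\cU_{\rm nt}\cup\cU_{\rm fib}.
\end{equation}
Put $\cQ=\cU\setminus\cU_{\rm nt}$ and $\partial\cQ=\cQ\cap\cU_{\rm fib}$. Deleting the nontoric Fano models gives an equivariant retraction
$$
\rho:(\cU,\cU_{\rm fib})\to(\cQ,\partial\cQ).
$$

We first extend classes from the fixed locus $\cQ^T$ to $\cQ$. As in \eqref{eqn:split}, for any pair $(Z,Z')$ of $\Gamma$-complexes there is a natural multiplicative splitting
\begin{equation}
\label{eqn:split2}
H^*_\cN(Z,Z';\Omega)=H^*_\Gamma\big(Z,Z';H^*(T,\Omega)\big).
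\end{equation}
So a class $c\in H^*_\Gamma(Z,Z';\cO(\ft^n))$ defines $\ch(c)\in H^*_\cN(Z,Z';\Omega)$.

\begin{prop}
\label{prop:glue}
There is a class $\varphi\in H^*_\cC(\cQ;\Omega)$ with the following properties.\\
$\mathrm{(i)}$ The restriction of $\rho^*\varphi$ to $\cU_{\rm nt}$ is nilpotent.\\
$\mathrm{(ii)}$ Let $c\in H^*_\Gamma(\cQ^T,\partial\cQ^T;\cO(\ft^n))$ and $e\ge0$. For all sufficiently divisible $j$, there is $x\in H^*_\cC(\cQ,\partial\cQ;\Omega)$ such that $\varphi^ex$ restricts to $\ch(\delta^jc)$.
\end{prop}

\begin{lemm}
\label{lemm:orbits}
For $\sigma\in\cQ^T$, the stabilizer $\cC_\sigma$ is a linear algebraic group defined over $\bar\Q$. In it, $T$ is its own centralizer and has normalizer $\cN_\sigma$. The $\Gamma$-orbits of chains in $\cQ^T$ are finite in number, and correspond bijectively to the $\cC$-orbits of chains in $\cQ$.
\end{lemm}

\begin{proof}
For two Fano models, $\Aut(X)\cap\Aut(X')$ is the stabilizer of the graph in $X\times X'$. So it is a closed subgroup of both groups, with the same algebraic structure. By Lemma~\ref{lemm:aut}, the stabilizer of a simplex \eqref{eqn:simplex} with $r\ge1$ is a union of components of $\cC_{X_1}$. Toric varieties and the group $G$ are defined over $\bar\Q$, and the first two assertions follow.

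The stabilizer of a simplex fixes its vertices. Hence the stabilizer of a chain in $\cQ$ is that of its largest member, and has rank $n$. So every chain is conjugate to one in $\cQ^T$. Suppose that $g\in\cC$ takes one chain of $\cQ^T$ to another. By conjugacy of maximal tori in the stabilizer, we can modify $g$ to normalize $T$. This gives the bijection.

There are finitely many toric Fano $n$-folds with canonical singularities \cite{BB}, so finitely many $X_1$ modulo $\Gamma$. By Lemma~\ref{lemm:aut}, each further $X_i$ is determined by a set of torus-invariant divisors on a toric terminalization of $X_1$. The same holds for each $L_j$, since $L(D)$ depends only on the support of an effective torus-invariant representative of $D$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:glue}]
For $p\ge0$, consider the groupoid whose objects are the chains $\sigma_0\supsetneq\dots\supsetneq\sigma_p$ in $\cQ^T$, and whose morphisms are the elements of $\cC$ taking one chain to another. By Lemma~\ref{lemm:orbits}, it is equivalent to the action groupoid of $\cC$ on such chains in $\cQ$.

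Each nonempty set of morphisms is a coset $\gamma\,\cC_{\sigma_0}$ with $\gamma\in\Gamma$, and so an affine variety over $\bar\Q$. Composition and the face functors are defined over $\bar\Q$. The nerves of these groupoids thus form a diagram $Z_{\bullet\bullet}$ of disjoint unions of affine varieties, whose complex points compute $H^*_\cC(\cQ;\Omega)$.

Let $\bH_\cC$ be the cohomology ring of the double complex $\cO(Z^\sharp_{\bullet\bullet})$. Let $\bH_\cC^{\rm rel}$ be its relative version, formed by cochains that vanish on the chains in $\partial\cQ$. Evaluation along \eqref{eqn:taylor} gives multiplicative maps
$$
\ch:\bH_\cC\to H^*_\cC(\cQ;\Omega),\qquad \ch:\bH_\cC^{\rm rel}\to H^*_\cC(\cQ,\partial\cQ;\Omega).
$$
Allowing only morphisms in $\cN$, we obtain $\bH_\cN$ and $\bH^{\rm rel}_\cN$, with restriction maps $\mathrm{res}$ that commute with $\ch$. The squaring map of $T$ acts by $2^b$ on $\bH^b(T)$. Therefore
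$$
\bH_\cN=H^*_\Gamma(\cQ^T;C(\ft)),\qquad \bH^{\rm rel}_\cN=H^*_\Gamma(\cQ^T,\partial\cQ^T;C(\ft)),
$$
compatibly with products and with \eqref{eqn:split2}. In particular, $\delta\in\bH_\cN$ and $c\in\bH_\cN^{\rm rel}$.

Filtering by $p$ gives spectral sequences $E\Rightarrow\bH_\cC$ and $E'\Rightarrow\bH_\cN$ with finitely many columns. On the first page, restriction is the map
\begin{equation}
\label{eqn:E1}
\bigoplus\bH^*(\cC_{\sigma_0})\to\bigoplus\bH^*(\cN_{\sigma_0}),
\end{equation}
where both sums run over the same finite set of orbits of chains.

Choose a Gram class $f_\sigma$ for each orbit in $\cQ^T$. If $\sigma\supset\sigma'$, then $a=f_\sigma$ and $b=f_{\sigma'}|_{\cC_\sigma}$ are both Gram classes of $\cC_\sigma$. By Proposition~\ref{prop:loc}~(i), their difference is killed by a power of $a$ and by a power of $b$. Hence
$$
a^m-b^m=(a-b)\sum_i a^ib^{m-1-i}=0
$$
for large $m$. So $F=(f_\sigma^m)$ is a $d_1$-cycle lifting $\delta^m$, and \eqref{eqn:E1} becomes an isomorphism when $F$ is inverted.

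Suppose that $F$ survives to $E_s$, with $s\ge2$. Then $E_s[1/F]\simeq E'_s[1/\delta]$. Since $\delta$ is a permanent cycle, $d_sF$ is killed by a power of $F$. The algebra $E_s$ is graded commutative, so
$$
d_s(F^l)=lF^{l-1}d_sF=0
$$
for large $l$. After increasing $m$ finitely many times, $F$ is represented by an even class $\hat f\in\bH_\cC$. The relative spectral sequences are modules over the absolute ones, and their first pages are given by some of the summands in \eqref{eqn:E1}. We conclude that
\begin{equation}
\label{eqn:lociso}
\bH_\cC^{\rm rel}[1/\hat f]\simeq\bH_\cN^{\rm rel}[1/\mathrm{res}(\hat f)].
\end{equation}
Put $\varphi=\ch(\hat f)$.

To prove (ii), note that $\nu=\delta^m-\mathrm{res}(\hat f)$ has positive filtration. So $\nu^s=0$ for some $s$, and
$$
\delta^{ml}c=\sum_{i<s}\binom li\,\mathrm{res}(\hat f)^{l-i}\,\nu^ic .
$$
By \eqref{eqn:lociso}, every term lies in $\mathrm{res}(\hat f^e\,\bH_\cC^{\rm rel})$ once $l$ is large. Now apply $\ch$.

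To prove (i), let $\sigma\in\cU_{\rm nt}$. After conjugation, $\rho(\sigma)\in\cQ^T$. Then $\cC_\sigma$ is an algebraic subgroup of $\cC_{\rho(\sigma)}$ of rank less than $n$, and $\varphi$ restricts to $\ch(f_{\rho(\sigma)})^m$ on $\cC_{\rho(\sigma)}$. Only finitely many Gram classes are involved. By Proposition~\ref{prop:loc}~(ii), a single power of $\rho^*\varphi$ therefore vanishes on all these $\cC_\sigma$.

For each $i$, take the union of the open stars in the order complex of $\cU_{\rm nt}$ of those $\sigma$ that have $i$ vertices. This invariant open set retracts equivariantly onto the set of such $\sigma$, so our power of $\rho^*\varphi$ vanishes on it. Since $\cX$ is finite-dimensional, finitely many of these open sets cover $\cU_{\rm nt}$. Nilpotence follows by taking relative cup products.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theo:main}]
Let $M$ be the rational character space of $T$. Every irreducible representation of $\GL_n$ occurs in $\Q[\ft^n]=\mathrm{Sym}(M)^{\otimes n}$ after a twist by an even power of the determinant. Such a twist is trivial on $\GL_n(\Z)$. So we may regard $V$ as a subspace of a multihomogeneous component of $\Q[\ft^n]$.

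Let $c\in H^q_!(\Gamma,V)$. All $T$-fixed Fano models are toric, so deleting them gives an equivariant map $(\cU')^T\to\cT$. Thus $c$ vanishes on $(\cU')^T$, and its pullback to $\cP^T$ lifts to a class
$$
c'\in H^q_\Gamma(\cP^T,(\cU')^T;V)=H^q_\Gamma(\cQ^T,\partial\cQ^T;V).
$$
By Proposition~\ref{prop:glue}~(i), some power $\rho^*\varphi^e$ lifts to $\eta\in H^*_\cC(\cU,\cU_{\rm nt};\Omega)$. Choose $j$ and $x$ as in part (ii), for $c'$ and $e$. By \eqref{eqn:cover} and excision,
$$
\eta\cup\rho^*x\in H^*_\cC(\cU,\cU_{\rm nt}\cup\cU_{\rm fib};\Omega)=H^*_\cC(\cP,\cU';\Omega).
$$
Since $\cU_{\rm nt}$ has no $T$-fixed points, this class restricts to $\ch(\delta^jc')$ on $(\cP^T,(\cU')^T)$. We forget supports and pull back along $\Phi$, obtaining
$$
u\in H^*_\cC(\cE;\Omega)=H^*(\cC,\Omega).
$$
The $T$-fixed polarizations span a contractible $\cN$-stable subcomplex of $\cE$, which $\Phi$ maps to $\cX^T$. Hence
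$$
u|_\cN=\ch(\delta^jc).
$$
As $H^*_!(\Gamma,V)$ is finite-dimensional, one $j$ serves for all $c$.

It remains to pass to rational coefficients. Let $(d_1,\dots,d_n)$ be the multidegree of $\delta^jV$, and put $d=\sum d_a$. Choose distinct elements $z_1,\dots,z_d$ of the transcendence basis, $d_a$ of them from the $a$th block. Evaluation on the homology classes
$$
v_1(z_1)\wedge\dots\wedge v_d(z_d)\in H_d(T,\Q),
$$
where $v_1,\dots,v_d$ are cocharacters, defines an equivariant map $\mathrm{ev}:H^d(T,\Q)\to M^{\otimes d}$. Choose a $\Q$-linear map $\lambda:\Omega\to\Q$ taking the value $1$ on $\frac{dz_1}{z_1}\wedge\dots\wedge\frac{dz_d}{z_d}$.

When $\ch$ of a polynomial is evaluated on one of these homology classes, the signs from the cup product cancel those from the product of forms. So, on polynomials of multidegree $(d_1,\dots,d_n)$, the map $\mathrm{ev}\circ\lambda\circ\ch$ is a nonzero multiple of full polarization. In particular it is injective. By complete reducibility, the resulting embedding $V\simeq\delta^jV\to M^{\otimes d}$ has an equivariant left inverse. Its composite with $\mathrm{ev}$ is a surjection $H^d(T,\Q)\to V$ under which $\lambda(u)$ maps to $c$.
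\end{proof}

\section{Large level}
\label{sect:level}

We now work over any field $k\supset\C$ and allow $n=1$, with the conventions of Section~\ref{sect:fano}. All fibrations are invariant, and we view them as subfields of $K$. For prime $N$, the rationality statement contained in the next proposition is due to Xu \cite{Xu}, and our induction follows his.

\begin{prop}
\label{prop:linear}
There is a constant $N_0(n)\ge3$ such that the following holds for $N\ge N_0(n)$. Let $K/k$ be as in Section~\ref{sect:fano}, of dimension $m\le n$, and let the exponent of $G$ divide $N$. Then $|G|\le N^m$. In case of equality, $G\simeq(\Z/N\Z)^m$, and:\\
$\mathrm{(i)}$ for every invariant Fano model $X$, the centralizer of $G$ in $\Aut(X)$ is a coordinate torus;\\
$\mathrm{(ii)}$ every flag of fibrations, possibly empty, lies in $\cT_S$ for some coordinate torus $S$.
\end{prop}

\begin{proof}
Assume that $|G|\ge N^m$, and let $X$ be an invariant Fano model. By boundedness, a fixed multiple of $-K_X$ embeds $X$ with bounded degree in a projective space of bounded dimension. The stabilizer $\mathbb G_m\times\Aut(X)$ of the affine cone is defined by equations of bounded degree.

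Intersect this stabilizer with the linear span of $G$ in the matrix algebra. The result is $\mathbb G_m\times S$, where $S\supset G$ is diagonalizable and has the same centralizer as $G$. By B\'ezout's theorem, $S$ has at most $b=b(n)$ components. Thus
$$
N^m\le|G|\le bN^{\dim S}.
$$
For $N>b$ we get $\dim S=m$. Then $S^0$ has a dense orbit and is its own centralizer. So $S=S^0$ is the centralizer of $G$, and $G=S[N]$.

The Galois group acts on the character lattice of $S$ through a finite group, trivially modulo $N$. Since $N\ge3$, it acts trivially. By Hilbert's Theorem 90, the eigenfunctions of $S$ can be chosen in $K$. This proves (i).

We prove the other assertions by induction on $m$. If there are no fibrations, Proposition~\ref{prop:map} provides an invariant Fano model, and we are done. Otherwise it suffices to consider a nonempty flag $L=L_1\subset L_2\subset\cdots$. Let $G_2$ be the kernel of the action on $L$, and $G_1=G/G_2$. Induction, applied to $L/k$ and $K/L$, gives $|G|\le N^m$.

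If equality holds, both $G_i$ are free $\Z/N\Z$-modules, and we can write $G=G_1\times G_2$. Put $k'=L^{G_1}$, so that $K=L\otimes_{k'}K^{G_1}$. By induction, $L/k$ has a coordinate system, and $K^{G_1}/k'$ has one adapted to the fields $L_i^{G_1}$. Their union is the required coordinate system.
\end{proof}

\begin{lemm}
\label{lemm:cusp}
Let $A_1,\dots,A_r$ be invariant polarizations. Let $B_1,\dots,B_r$ be invariant base point free classes such that the $L(B_i)$ are fibrations, totally ordered by inclusion. For large $m$ and every cell $c$ of the simplex spanned by the $A_i+mB_i$, the vertex $v(c)$ is a fibration containing some $L(B_i)$.
\end{lemm}

\begin{proof}
Write $D_c\sim_\Q K_W+\sum t_i(A_i+mB_i)$. The general fiber of the largest $L(B_i)$ is uniruled. So $W$ has a covering family of curves $\ell$ with $K_W\cdot\ell<0$ and $B_i\cdot\ell=0$ for all $i$. From $D_c\cdot\ell\ge0$ we get $t_i\ge\epsilon$ for some $i$, where $\epsilon>0$ is independent of $m$ and $c$.

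Take $m>2n/\epsilon$, and write $D_c\sim_\Q K_W+\Delta+mt_iB_i$, with $\Delta$ big and $(W,\Delta)$ klt. Let $W\to Z$ be the morphism defined by $B_i$. The pair $(W,\Delta)$ has a log terminal model $(W',\Delta')$ over $Z$.

By the cone theorem, each $(K_{W'}+\Delta')$-negative extremal ray is spanned by a curve on which $K_{W'}+\Delta'$ has degree at least $-2n$. Such a curve is not contracted in $Z$. Hence $K_{W'}+\Delta'+2nB_i$ is nef. It follows that $K_W+\Delta+2nB_i$ is pseudo-effective, and so $\Q$-effective. Since $mt_i>2n$, we obtain $L(D_c)\supset L(B_i)$.
\end{proof}

From now on $K=k(T)$ and $G=T[N]$, with $N\ge N_0(n)$.

\begin{proof}[Proof of Theorem~\ref{theo:tits}]
The complex in question is
$$
\cY=\Tb\cup\bigcup_S\Cone\cT_S,
$$
with one cone vertex for each coordinate torus $S$. Send each invariant Fano model to the torus of Proposition~\ref{prop:linear}~(i). By Lemma~\ref{lemm:aut}, this defines a simplicial map $\cX\to\cY$. Let $\Phi':\cE\to\cY$ be its composite with $\Phi$. It takes a simplex of $S$-fixed polarizations into $\Cone\cT_S$.

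Let $\cY_0\subset\cY$ be a finite subcomplex. It suffices to show that its inclusion factors through $\Phi'$ up to homotopy.

For each simplex $\sigma$ of $\cY_0$, choose an invariant polarization $A_\sigma$. If $\sigma$ contains a fibration, let $L_\sigma$ be the smallest one, and choose an invariant base point free class $B_\sigma$ with $L(B_\sigma)=L_\sigma$. Otherwise put $B_\sigma=0$. If $\sigma$ contains a torus $S$, choose both classes on a toric model for $S$. For large $m$, define a simplicial map on the barycentric subdivision by
$$
\Psi:\cY_0\to\cE,\qquad\sigma\mapsto A_\sigma+mB_\sigma .
$$

To a chain $\sigma_0\subset\dots\subset\sigma_p$ we assign the subcomplex
$$
\begin{cases}
\Cone\cT_S,&\text{if }\sigma_0=\{S\},\\
\{L\in\cT_S: L\supset L_{\sigma_p}\},&\text{if }\sigma_0\supsetneq\{S\},\\
\{L\in\Tb: L\supset L_{\sigma_p}\},&\text{if $\sigma_0$ contains no torus.}
\end{cases}
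$$
Each of these is a cone, and passing to a subchain can only make it smaller. So the assignment is a contractible carrier. It carries $\Phi'\Psi$, by Lemma~\ref{lemm:cusp} and the property of $S$-fixed polarizations noted above.

It also carries the simplicial map that sends $\sigma$ to $L_\sigma$, or to $S$ if $\sigma=\{S\}$. This map selects a vertex of each simplex, so it is homotopic to the inclusion. By the carrier lemma, so is $\Phi'\Psi$. Hence $\cY$ is contractible.

It follows that
$$
\widetilde H_i(\Tb)\simeq H_{i+1}(\cY,\Tb)\simeq\bigoplus_S\widetilde H_i(\cT_S),
$$
and the Solomon--Tits theorem gives the last assertion.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{coro:exact}]
For (i), the left side is $H^*_\cC(\cY,\Tb)$, because $\cY$ is contractible. Apply excision and Shapiro's lemma.

For (ii), Proposition~\ref{prop:linear} and \cite{RY} identify the types $X$ with the $\GL_n(\Z)$-orbits of embeddings $G\to T$. The determinant is trivial on $\Gamma$, as $N\ge3$. Now combine \eqref{eqn:symbols} with Theorem~\ref{theo:tits} and Shapiro's lemma.
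\end{proof}

\begin{proof}[Proof of Theorem~\ref{theo:noether}]
Let $\cC'\subset\cC$ be generated by $\Gamma$ and the elementary transformations. It contains $\cN$. We prove $\cC'=\cC$ by induction on $n$, for all $k$ at once. For $n=1$, the contractible complex $\cY$ is the discrete set $\cC/\cN$, so $\cC=\cN=T$.

Let $L\in\cT$. Choose a basis of characters $y_1,\dots,y_n$ with $L=k(y_1,\dots,y_r)$. We claim that $\cC_L\subset\cC'$. By induction, applied to $L/k$, we reduce to an element that acts trivially on $L$. It is determined by an equivariant automorphism of $k'(y_{r+1},\dots,y_n)$ over $k'=k(y_1^N,\dots,y_r^N)$. Induction over $k'$ proves the claim.

Next, $\cC_L$ acts transitively on the coordinate tori $S$ with $L\in\cT_S$. Indeed, choose coordinates $y_i'$ for $S$ with $L=k(y_1',\dots,y_r')$. By \cite{RY}, applied to $L$, we may assume that $y_i'$ and $y_i$ have the same weight for $i\le r$. By \cite{RY}, applied to $K$, the remaining weights have the same determinant up to sign, modulo the span of the first $r$. After a monomial change of $y'_{r+1},\dots,y'_n$, all weights agree. Then $y_i\mapsto y_i'$ defines an element of $\cC_L$.

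The complex $\cY$ is connected, and by Proposition~\ref{prop:linear}~(ii) it is the union of the cones over the $\cT_S$. So any two coordinate tori are joined by a sequence in which consecutive members share a fibration. Therefore $\cC'$ acts transitively on $\cC/\cN$, and $\cC'=\cC$.

For $n\ge3$, the group $\Gamma$ is generated by the $\mathrm{SL}_n(\Z)$-conjugates of the $N$th power of an elementary matrix \cite{Mennicke}. These are elementary transformations.

For $n=2$, the complex $\cY$ is a tree. By the transitivity just proved, $\cC\backslash\cY$ is a star with one edge for each cusp of $\Gamma$. So $\cC$ is the amalgam of $\cN$ with the corresponding groups $\cC_L$, along the subgroups $\cN_L$. By the case $n=1$, the group $\cC_L$ consists of the maps
$$
(y_1,y_2)\mapsto(ay_1,\,y_2\,h(y_1^N)).
$$
Hence the elementary transformations generate the same subgroup as the $\cC_L$, $L\in\cT$. This subgroup is normalized by $\Gamma$, and so is normal in $\cC$. The quotient is $\Gamma$ modulo the stabilizers of all cusps, which is $\pi_1(X(N))$.
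\end{proof}

\end{document}
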